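\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\ord}{ord}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbb U}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\p}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\mf}{\mathfrak}
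\newcommand{\bchi}{\boldsymbol\chi}
\newcommand{\e}{\epsilon}

\title{A Hasse principle for multiplicative recurrence in rings of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field. We show that the rational points of a rational curve in $\mathbb G_m^\ell$ form a set of multiplicative recurrence if and only if an explicit condition holds at every place of $K$. We assume that the points at infinity have degree at most two, and that the orders of vanishing at the rational ones generate $\Z^\ell$. This gives a Rado-type criterion, with all variables monochromatic, for a family of four-variable equations of arbitrary degree. It also gives density regularity in pairs for curves of arbitrary degree. The main tool is a generalized von Neumann theorem for arbitrary bounded functions of any number of irreducible binary quadratic forms over $K$.
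\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Partition and density regularity}
An equation is \emph{partition regular} over a ring if every finite coloring of the nonzero elements admits a solution whose entries all have one color. Rado \cite{Rado} decided this property for linear equations. For nonlinear homogeneous equations in few variables it is poorly understood. The best known test case is the question of Erd\H{o}s and Graham about $x^2+y^2=z^2$. See \cite{HKM,Leng} for the case of two colors.

Much of the recent progress concerns two of the variables. Frantzikinakis and Host \cite{FH} found solutions of $ax^2+by^2+cz^2=0$ with $x,y$ of the same color when $-ac$, $-bc$ and $-(a+b)c$ are squares. Sun \cite{Sun} extended this to all number fields. Over $\Z$, Frantzikinakis, Klurman and Moreira reduced the hypothesis to the first two squares in \cite{FKM1}, and to either one of them in \cite{FKM2}. Donoso, Ferr\'e Moragues, Koutsogiannis and Sun \cite{DFKS} proved the version with two squares over imaginary quadratic fields, and asked about real fields and about a single square. Results on all three variables are available for colorings defined by multiplicative functions \cite{FKM1,FM,AM}.

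These works write $x/y$ as a rational function $R(t)$ and average multiplicative functions along $R$. Their unconditional results for arbitrary colorings allow $R$ at most one irreducible quadratic factor. In this paper we allow any number of such factors, any number field, and several ratios at once. In this generality we determine exactly when recurrence holds, provided there are enough linear factors.

Throughout, $K$ is a number field of degree $D$, $\OO$ is its ring of integers, and $\OO^*=\OO\setminus\{0\}$. A \emph{multiplicative F\o lner sequence} is a sequence of finite sets $F_j\subset\OO^*$ with $|F_j\cap xF_j|/|F_j|\to1$ for all $x\in\OO^*$. A set $\Lambda\subset\OO^*$ has \emph{positive density} if $\limsup_j|\Lambda\cap F_j|/|F_j|>0$ for some such sequence. Every finite coloring has a color class of positive density.

Our first result treats all the variables of an equation. For a nonzero binary form $p(m,n)$, let $p^+$ be the coefficient of the highest power of $m$ that occurs in $p$. Let $p^-$ be the coefficient of the highest power of $n$.

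\begin{theorem}\label{T:four}
Let $p,q\in\OO[m,n]$ be coprime forms of the same degree whose irreducible factors over $K$ have degree at most $2$. Suppose that $pq$ has a simple linear factor proportional to neither $m$ nor $n$. Let $c\,(t-1)^e$ be the leading term of $p(t,1)/q(t,1)$ at $t=1$. For the equation
\begin{equation}\label{E:four}
x\,q(m,n)=y\,p(m,n)
\end{equation}
in the unknowns $x,y,m,n$, the following are equivalent.
\begin{enumerate}
\item It is partition regular over $\OO$.
\item Every set of positive density contains a solution with $x\ne y$ and $m\ne n$.
\item Either $p^+=q^+$, or $p^-=q^-$, or $c$ is an $e$-th power in every completion of $K$. (For $e=0$ the last condition means $c=1$.)
\end{enumerate}
\end{theorem}

For example, if $\lambda\in\Z\setminus\{0\}$, then
\[
x\,(m^2+n^2)(m^2+2n^2)=\lambda\, y\,(m+n)\,n^3
\]
is partition regular over $\Z$ exactly when $\lambda\in\{1,2,3\}$. Conditions resembling (3) are known to be necessary for wide classes of equations \cite{BLM}. The content of the theorem is their sufficiency.

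For a single ratio there is often no local obstruction at all.

\begin{theorem}\label{T:pairs}
Suppose that all zeros and poles of $R\in K(t)$ have degree at most $2$ over $K$, and that one of them is simple and $K$-rational. Then every set $\Lambda\subset\OO^*$ of positive density contains distinct $x,y$ with $x/y=R(t)$ for some $t\in K$. One may require $x,y$ to be divisible by any element of $\OO^*$ chosen after $t$.
\end{theorem}

When $R$ has degree two, this covers $ax^2+by^2+cz^2=0$ over every number field in which $-ac$ or $-bc$ is a square. For an example of higher degree, recall that an \emph{Euler brick} is a box with integer edges and integer face diagonals. If $\alpha^2+\beta^2=\gamma^2$, Saunderson's brick has edges $\alpha(4\beta^2-\gamma^2)$, $\beta(4\alpha^2-\gamma^2)$ and $4\alpha\beta\gamma$, up to sign. For $(\alpha,\beta,\gamma)=(t^2-1,2t,t^2+1)$, the ratio of the last two edges is
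\[
\frac{(t^2-3)(3t^2-1)}{4(t-1)(t+1)(t^2+1)} .
\]
So every finite coloring of $\N$ has an Euler brick with two edges of the same color.

Both theorems are cases of a Hasse principle, Theorem \ref{T:main}, which is our main result. We do not settle the partition regularity of $ax^2+by^2+cz^2=0$ in all three variables. Section \ref{SS:further} explains where the method stops.

\subsection{Number-theoretic tools}
We follow \cite{FKM1,FKM2,DFKS} in splitting multiplicative functions into aperiodic and pretentious ones.

\subsubsection{A generalized von Neumann theorem}
The main new input is Theorem \ref{T:vN}. It says that an average of
\[
f_0(L_0(m,n))\cdots f_s(L_s(m,n))\;g_1(Q_1(m,n))\cdots g_r(Q_r(m,n))
\]
is controlled by the Gowers norms of $f_0$. Here the $L_j$ are linear forms, the $Q_i$ are irreducible quadratic forms, and all the functions are merely bounded. For $r=0$ this is classical \cite{GT}. For $r=1$, a multiplicative $g_1$ can be removed by the Cauchy--Schwarz inequality, as in \cite{FH,FKM2}. A related reduction appears in \cite{GS}. That step doubles the remaining quadratic forms, so it cannot be iterated.

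We use counting instead. We split most points $(m,n)$ into finite cells. On a cell the values of $f_0$ behave like independent random variables, while each $Q_i$ takes few distinct values. There are then too few choices for the $g_i$ to imitate $f_0$. Playing a union bound against a concentration inequality is familiar from Tao's entropy decrement argument \cite{Tao}. The count is also in the spirit of lower bounds for locally decodable codes \cite{KT}.

\subsubsection{Characterizations for completely multiplicative functions}
We need the aperiodic--pretentious dichotomy over every number field, together with a concentration estimate. These are Theorem \ref{T:dich} and Proposition \ref{P:conc}. They adapt \cite{FKM2,DFKS} by standard methods.

\subsection{Organization of the paper}
Section \ref{S:statements} states the main results and derives the applications. Section \ref{S:outline} reduces Theorem \ref{T:main} to a limit formula, and Section \ref{S:background} collects the background. Sections \ref{S:class} and \ref{S:vN} prove the two tools. Section \ref{S:recurrence} proves the limit formula. The appendix contains the estimate for linear forms.

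\section{Precise statements of the main results}\label{S:statements}

\subsection{The main density regularity result and applications}
Let $R=(R_1,\dots,R_\ell)$ be a tuple of nonzero elements of $K(t)$. For a point $t_0$ of the projective line, put
\[
e(t_0)=(\ord_{t_0}R_1,\dots,\ord_{t_0}R_\ell)\in\Z^\ell .
\]
We call $t_0$ a \emph{boundary point} if $e(t_0)\neq0$. We evaluate $R$ only at other points. A \emph{local parameter} at $t_0\in\PP^1(K_v)$ is a M\"obius function over $K_v$ that vanishes at $t_0$.

\begin{definition}
The tuple $R$ is \emph{admissible} if every boundary point has degree at most $2$ over $K$, and the vectors $e(t_0)$ with $t_0\in\PP^1(K)$ generate $\Z^\ell$.

It satisfies the \emph{Rado condition at the place $v$} if there are $t_0\in\PP^1(K_v)$ and a local parameter $u$ at $t_0$ such that
\[
R_i=u^{e_i(t_0)}\,(1+O(u))\qquad(1\le i\le\ell).
\]
\end{definition}

For instance, the condition holds if $R(t_0)=(1,\dots,1)$. Let $\MM$ be the compact group of completely multiplicative functions $\OO^*\to S^1$. We identify it with the dual of the discrete group $K^\times$.

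\begin{theorem}\label{T:main}
For an admissible $R$, the following are equivalent.
\begin{enumerate}
\item[(i)] $R$ satisfies the Rado condition at every place of $K$.
\item[(ii)] For every measure preserving action $T$ of $(K^\times)^\ell$ on a probability space $(X,\mu)$, every measurable $A$ and every $\e>0$, there are infinitely many $t\in K$ with
\[
\mu(A\cap T_{R(t)}^{-1}A)>\mu(A)^2-\e .
\]
\item[(iii)] For every $\Lambda\subset\OO^*$ of positive density, there are infinitely many $t\in K$ such that all the sets $\Lambda\cap R_i(t)^{-1}\Lambda$ have positive density.
\item[(iv)] For every finite coloring of $\OO^*$, there are $t\in\PP^1(K)$ and $x_1,y_1,\dots,x_\ell,y_\ell$ of one color with $x_i/y_i=R_i(t)$ for all $i$.
\item[(v)] For all $\chi_1,\dots,\chi_k\in\MM$ and $\e>0$, there is $t\in\PP^1(K)$ with $|\chi_a(R_i(t))-1|<\e$ for all $a,i$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:pairs} assuming Theorem \ref{T:main}]
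The simple rational zero or pole makes $R$ admissible. After rescaling the local parameter there, the Rado condition holds at every place. Apply (iii), choosing $t$ with $R(t)\neq1$. The last assertion holds because the multiples of a fixed element have density $1$ along every F\o lner sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:four} assuming Theorem \ref{T:main}]
Take $R=(t,\,p(t,1)/q(t,1))$. The vector $e(0)$ has first coordinate $1$, and the simple linear factor gives the vector $(0,\pm1)$. So $R$ is admissible.

Since $p$ and $q$ are coprime, a solution of \eqref{E:four} in $\OO^*$ is the same as a relation $(m/n,x/y)=R(t)$. Thus (1) is (iv). Also (iii) implies (2), and (2) implies (1).

It remains to identify (3) with (i). The first coordinate of $R$ forces $t_0\in\{\infty,0,1\}$ in the Rado condition. At $t_0=\infty$ it forces $u\sim1/t$, and the condition becomes $p^+=q^+$. At $t_0=0$ it forces $u\sim t$, and the condition becomes $p^-=q^-$. At $t_0=1$ we may take $u=u_0(t-1)$ with any $u_0\in K_v^\times$, and the condition becomes $c=u_0^e$.
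\end{proof}

Part (v) also extends the level set theorems of \cite{FKM1,AM} for Pythagorean triples to number fields.

\begin{corollary}
Let $a,b,c\in\OO^*$, with $-ac$ and $-bc$ squares in $K$. The following are equivalent.
\begin{enumerate}
\item One of $a+b$, $b+c$, $a+c$, $a+b+c$ vanishes.
\item For all $\chi_1,\dots,\chi_k\in\MM$ and $\e>0$, the equation $ax^2+by^2+cz^2=0$ has a solution in $\OO^*$ with all of $\chi_j(x),\chi_j(y),\chi_j(z)$ within $\e$ of $1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The conic has a rational point, so we may parametrize it and take $R=(x/z,y/z)$. The lines $x=0$ and $y=0$ meet it in rational points, with vectors $(1,0)$ and $(0,1)$. So $R$ is admissible. The Rado condition at any place says that the conic contains one of $(1:1:1)$, $(0:1:1)$, $(1:0:1)$, $(1:1:0)$. This is (1). Finally (v) is equivalent to (2), since we may multiply a solution by $z^{h-1}$, where $h\ge1$ is chosen with every $\chi_j(z)^h$ close to $1$.
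\end{proof}

\subsection{Characterizations for completely multiplicative functions}
Put $K_\infty=K\otimes_\Q\R$. A \emph{progression} in $\OO^k$ is a family of sets
\[
\cA_N=\{z\in\OO^k:\ z\equiv z_0 \bmod \mf w,\ z\in N\Omega\},\qquad N\in\N,
\]
where $\mf w$ is a nonzero ideal and $\Omega\subset K_\infty^k$ is bounded and Jordan measurable. A finite union of progressions is a \emph{regular family}. Regular families are closed under intersections and differences. They are also closed under images and preimages by matrices over $\OO$ with nonzero determinant.

\begin{definition}
A function $\chi\in\MM$, extended by $\chi(0)=0$, is \emph{aperiodic} if $\sum_{x\in\cA_N}\chi(x)=o(N^D)$ for every progression in $\OO$.

It is \emph{pretentious} if $\chi(x)=\prod_v\chi_v(x)$ for $x\in K^\times$, where the $\chi_v\colon K_v^\times\to S^1$ are continuous characters, and for all but finitely many primes $\p$ we have
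\[
\chi_\p(x)=e^{i\theta_\p\ord_\p(x)},\qquad |\theta_\p|\le\pi,\qquad \sum_\p\frac{\theta_\p^2}{\NN\p}<\infty .
\]
\end{definition}

The pretentious functions form a group. Unlike \cite{DFKS}, we test aperiodicity on all regions and allow arbitrary characters at infinity. This is what accommodates infinitely many units.

\begin{theorem}\label{T:dich}
Every $\chi\in\MM$ is aperiodic or pretentious.
\end{theorem}

\subsection{The generalized von Neumann theorem}
Fix a $\Z$-basis of $\OO$. Let $[N]$ be the set of elements whose coordinates are at most $N$ in absolute value, and let $\U$ be the closed unit disc. A function $f\colon\OO\to\U$, which may depend on $N$, is \emph{uniform} if for all $k,C\geq1$
\[
\sum_{x,h_1,\dots,h_k\in\OO}\ \prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\big(f1_{[CN]}\big)(x+\omega\cdot h)=o\big(N^{(k+1)D}\big).
\]
Here $\mathcal C$ is complex conjugation. In other words, all Gowers norms of $f$ tend to zero.

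\begin{theorem}\label{T:vN}
Let $L_0,\dots,L_s\in\OO[m,n]$ be nonzero linear forms, with $L_0$ proportional to none of the others. Let $Q_1,\dots,Q_r\in\OO[m,n]$ be quadratic forms that are irreducible over $K$. Let $f_j,g_i\colon\OO\to\U$ be arbitrary functions, which may depend on $N$. If $f_0$ is uniform, then for every regular family $\cA$ in $\OO^2$,
\[
\sum_{z\in\cA_N}\ \prod_{j=0}^sf_j(L_j(z))\prod_{i=1}^rg_i(Q_i(z))=o(N^{2D}).
\]
\end{theorem}

\begin{remark}
No single Gowers norm suffices for all $r$. Over $\Z$ take $Q_i=m^2+in^2$ for $1\le i\le d+1$. Then $d!\,n^{2d}$ is an integer combination of the $Q_i^d$. So every phase $e^{2\pi i\alpha n^{2d}}$ has the form $\prod_ig_i(Q_i)$.
\end{remark}

\subsection{Notation}
We write $\NN$ for the absolute norm and $\E$ for the average over a finite set. For a scalar, vector or matrix $x$ over $K_\infty$ and an infinite place $v$, we let $|x|_v$ be the largest ordinary absolute value of an entry at $v$. We put $\|x\|=\max_{v\mid\infty}|x|_v$. Elements of $\OO^2$ are column vectors. For $\bchi\in\MM^\ell$ and $e\in\Z^\ell$ we write $\bchi^e=\prod_i\chi_i^{e_i}$ and $\bchi(R(t))=\prod_i\chi_i(R_i(t))$. The set $S_w$ consists of the infinite places and the primes of norm at most $w$.

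\section{An outline for the proof of the density regularity result}\label{S:outline}

\subsection{Reductions}
We first dispose of the easy implications in Theorem \ref{T:main}. Furstenberg's correspondence principle, applied to $\Lambda^\ell\subset(K^\times)^\ell$, shows that (ii) implies (iii). Clearly (iii) implies (iv). Coloring by approximate values of the $\chi_a$ shows that (iv) implies (v).

To see that (v) implies (i), suppose that the Rado condition fails at $v$. Near any $t_0\in\PP^1(K_v)$ write $R_i=c_iu^{e_i}(1+O(u))$. The subgroup
\[
\{(u_0^{e_1},\dots,u_0^{e_\ell}):u_0\in K_v^\times\}
\]
of $(K_v^\times)^\ell$ is closed. It does not contain $c=(c_1,\dots,c_\ell)$, since otherwise we could rescale $u$. So some continuous character $\psi$ of $(K_v^\times)^\ell$ is trivial on this subgroup and has $\psi(c)\ne1$. Then $\psi(R(t))$ stays away from $1$ on a neighborhood of $t_0$. Finitely many such neighborhoods cover $\PP^1(K_v)$. The components of the corresponding characters, restricted to $K^\times$, violate (v).

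It remains to prove that (i) implies (ii).

\subsection{Averaging schemes}\label{SS:schemes}
Assume (i). For each place $v$, fix a point and a local parameter $u$ as in the Rado condition, and let $e_v$ be the vector of orders at that point.

Choose finite sets $U_{v,j}\subset K^\times$, $j\in\N$, forming a F\o lner sequence of $K^\times$. After dilating them, we may assume that their elements tend uniformly to $0$ in $K_v$ as $j\to\infty$. Let $Y_{v,j}\subset\PP^1(K_v)$ be the set of points with $u\in U_{v,j}$. After a further dilation it contains no boundary point.

A nontrivial continuous character of $K_v^\times$ is nontrivial on $K^\times$, so its averages over $U_{v,j}$ tend to $0$. Hence, for every tuple $\bchi_v$ of continuous characters of $K_v^\times$,
\begin{equation}\label{E:local}
\lim_{j\to\infty}\ \E_{t\in Y_{v,j}}\bchi_v(R(t))=1_{\{\bchi_v^{e_v}=1\}} .
\end{equation}

Given $w,j\in\N$ and $\mathbf t=(t_v)\in\prod_{v\in S_w}Y_{v,j}$, choose a progression $\cA^{\mathbf t}$ in $\OO^2$ with the following properties. Its region $\Omega$ is convex and open, and its modulus involves only primes of $S_w$. For all $(m,n)\in\cA^{\mathbf t}_N$, all $v\in S_w$ and all $i$, the ratio $R_i(m/n)/R_i(t_v)$ is within $1/j$ of $1$ in $K_v$. Such a progression exists by continuity and the Chinese remainder theorem. For a function $\varphi$ on $\PP^1(K)$, put
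\[
\E_{w,j,N}\varphi=\E_{\mathbf t}\ \E_{(m,n)\in\cA^{\mathbf t}_N}\varphi(m/n).
\]

\subsection{A limit formula}
The next proposition is proved in Section \ref{S:recurrence}.

\begin{proposition}\label{P:limit}
Let $R$ be admissible and satisfy (i). There are Borel functions $b_X\colon\MM^\ell\to\U$, $X\in\N$, equal to $1$ at the trivial character, such that for every $\bchi\in\MM^\ell$
\[
\lim_{w\to\infty}\limsup_{j\to\infty}\limsup_{N\to\infty}\Big|\E_{w,j,N}\bchi(R(\cdot))-b_N(\bchi)\overline{b_w(\bchi)}\Big|=0 .
\]
\end{proposition}

We deduce (ii). By Bochner's theorem there is a finite positive measure $\sigma$ on $\MM^\ell$ with
\[
\mu(A\cap T_\gamma^{-1}A)=\int\bchi(\gamma)\,d\sigma(\bchi).
\]
The mean ergodic theorem gives $\sigma(\{1\})\ge\mu(A)^2$. By the proposition and Fatou's lemma,
\[
\lim_{w\to\infty}\limsup_{j\to\infty}\limsup_{N\to\infty}\Big|\E_{w,j,N}\,\mu(A\cap T_{R(\cdot)}^{-1}A)-\langle b_N,b_w\rangle_{L^2(\sigma)}\Big|=0 .
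\]
Choose a subsequence along which $b_X$ converges weakly in $L^2(\sigma)$, say to $b$. Letting first $N$ and then $w$ tend to infinity along it, we get
\[
\langle b_N,b_w\rangle\longrightarrow\|b\|^2\ge\sigma(\{1\})\ge\mu(A)^2 .
\]
So for suitable $w$ and $j$, the average exceeds $\mu(A)^2-\e/2$ for arbitrarily large $N$. Each fixed $t$ has weight tending to $0$ as $N\to\infty$. This proves (ii).

\section{Number theoretical background}\label{S:background}

We quote three results.

\begin{theorem}[Hal\'asz's theorem for ideals, {\cite[Theorem 6.1]{LR}}]\label{T:Halasz}
Let $g$ be a $\U$-valued multiplicative function on the nonzero ideals of $\OO$. If $\sum_{\NN\mf b\le X}g(\mf b)$ is not $o(X)$, then for some $\tau\in\R$
\[
\sum_\p\frac{1-\operatorname{Re}\big(g(\p)\NN\p^{-i\tau}\big)}{\NN\p}<\infty .
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.12]{Sun}}; see \cite{FH} for $K=\Q$]\label{T:Sun}
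Every aperiodic $\chi\in\MM$ is uniform.
\end{theorem}

In \cite{Sun}, aperiodicity is tested on the multidimensional arithmetic progressions inside $[N]$. Our definition implies this version, uniformly in the progression. Indeed, those with a large step have small density, and the rest are approximated by finitely many regular families.

\begin{theorem}[Mahler's compactness criterion]\label{T:Mahler}
For every $\eta>0$ there is $B\geq1$ with the following property. If $g\in SL_2(K_\infty)$ and $\|gz\|>\eta$ for all nonzero $z\in\OO^2$, then $\|g\gamma\|\le B$ for some $\gamma\in SL_2(\OO)$.
\end{theorem}

The next lemma supplies many automorphisms of a quadratic form.

\begin{lemma}\label{L:moves}
Let $Q_1,\dots,Q_r\in\OO[m,n]$ be quadratic forms, irreducible over $K$. There are a constant $C$ and a set $\mathcal P$ of principal prime ideals, with $\sum_{\p\in\mathcal P}1/\NN\p=\infty$, such that the following holds for each $Q=Q_i$.
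\begin{enumerate}
\item For $\p\in\mathcal P$, the polynomial $Q(x,1)$ has two simple roots modulo $\p$.
\item Let $q$ generate a squarefree product of primes in $\mathcal P$. Let $z\in\OO^2$ be nonzero modulo every $\p\mid q$, and suppose that $k$ of these primes satisfy $\ord_\p Q(z)=1$. Then there are $2^k$ distinct $\tau\in SL_2(K)$ such that
\[
Q\circ\tau=Q,\qquad\|\tau\|\le C,\qquad\tau(\OO z+q\OO^2)\subset\OO^2,
\]
and $\tau z$ is nonzero modulo every $\p\mid q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Q=am^2+bmn+cn^2$ and $\Delta=b^2-4ac$, and put
\[
\Theta=\begin{pmatrix}-b&-2c\\2a&b\end{pmatrix}.
\]
Then $\Theta^2=\Delta$. So $F=K[\Theta]$ is a quadratic extension of $K$ whose norm is the determinant, and $\OO[\Theta]$ is an order in it. The map $\iota(m,n)=2am+bn+n\Theta$ satisfies $\iota(\Theta z)=\Theta\,\iota(z)$ and $\det\iota(z)=4aQ(z)$. Hence $Q\circ\alpha=\det(\alpha)\,Q$ for $\alpha\in F$.

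Let $\mathcal P$ be the set of primes such that, for each of the $r$ forms, $\p\nmid2a\Delta$ and $\p=(\det\Pi)$ for some $\Pi\in\OO[\Theta]$. Consider the ray class field of each $F$ modulo the conductor of $\OO[\Theta]$. All but finitely many primes of $K$ that split completely in these fields belong to $\mathcal P$. So the sum of reciprocals diverges.

Fix $\p\in\mathcal P$, and write $\Pi=\alpha+\beta\Theta$ and $\bar\Pi=\alpha-\beta\Theta$. We have $\p\nmid\alpha$, since otherwise $\p\mid\beta$ and $\p^2\mid\det\Pi$. Modulo $\p$, the matrices $\Pi,\bar\Pi$ are singular and their sum $2\alpha$ is invertible. So their images are two distinct lines, and $Q$ vanishes on both. These are all the zeros of $Q$ modulo $\p$. Since $\p\nmid a$, this proves (1). Also $\Pi$ and $\bar\Pi$ generate the two distinct primes of $F$ above $\p$.

For (2), let $I_0$ be the set of $\p\mid q$ with $\ord_\p Q(z)=1$. For $\p\in I_0$, name the two matrices so that $z\in\Pi_\p\OO^2$. Then $\OO z+q\OO^2\subset\Pi_\p\OO^2$. For $I\subset I_0$, put
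\[
\tau_I=\varepsilon_I\prod_{\p\in I}\bar\Pi_\p\Pi_\p^{-1},
\]
where $\varepsilon_I$ is a unit of $\OO[\Theta]$ of determinant $1$. By Dirichlet's unit theorem, these units are cocompact in the determinant one subgroup of $F\otimes_\Q\R$. So we can choose $\varepsilon_I$ with $\|\tau_I\|\le C$.

The $\tau_I$ have determinant $1$ and preserve $Q$. They generate distinct fractional ideals of $F$, so they are distinct. The factors of $\tau_I$ commute, and the factor indexed by $\p$ is integral and invertible away from $\p$. Checking one prime at a time gives $\tau_I(\OO z+q\OO^2)\subset\OO^2$. It also shows that $\tau_Iz$ is nonzero modulo any $\p\mid q$ outside $I$. For $\p\in I$ the same holds because $\p^2\nmid Q(\tau_Iz)=Q(z)$.
\end{proof}

\section{A classification result for completely multiplicative functions}\label{S:class}

\subsection{The dichotomy}
\begin{proof}[Proof of Theorem \ref{T:dich}]
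Suppose that $\chi$ is not aperiodic. Then there are $a\in\OO^*$, an ideal $\mf w$, and a continuous compactly supported function $\phi$ on $K_\infty^\times$ such that
\begin{equation}\label{E:notaper}
\sum_{x\equiv a\bmod\mf w}\chi(x)\phi(x/N)\ne o(N^D).
\end{equation}
Write $(a)=\mf d\mf a$ and $\mf w=\mf d\mf m$, with $\mf a$ and $\mf m$ coprime. Let $K_{\mf m}$ be the group of $y\in K^\times$ with $\ord_\p(y-1)\ge\ord_\p\mf m$ for all $\p\mid\mf m$. The nonzero $x\equiv a\bmod\mf w$ are exactly the elements $ay$ with $y\in K_{\mf m}$ and $y\mf a\subset\OO$.

Let $U$ be the group of units in $K_{\mf m}$. It is discrete in $K_\infty^\times$, so $\chi|_U$ extends to a continuous character $\omega_0$ of $K_\infty^\times$. Up to a factor of modulus $1$, the sum in \eqref{E:notaper} equals
\[
\sum_{\substack{y\in K_{\mf m}/U\\ y\mf a\subset\OO}}(\chi\bar\omega_0)(y)\,\phi^*(y/N),\qquad\text{where }\ \phi^*(x)=\sum_{\varepsilon\in U}\omega_0(\varepsilon x)\phi(a\varepsilon x).
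\]

The group $K_\infty^\times/U$ is the product of $\R_{>0}$ and a compact group, and $\phi^*$ is continuous and compactly supported on it. So $\phi^*$ is a uniform limit of combinations of functions $\omega_1(x)1_{\alpha<\NN x\le\beta}$. Here $\omega_1$ is a character of $K_\infty^\times/U$, and $\beta$ stays bounded. Only $O(N^D)$ classes $y$ are involved. Therefore there is a continuous character $\omega$ of $K_\infty^\times$, with $\chi\bar\omega$ trivial on $U$, such that
\begin{equation}\label{E:ideals}
\sum_{\substack{y\in K_{\mf m}/U\\ y\mf a\subset\OO,\ \NN(y\mf a)\le X}}(\chi\bar\omega)(y)\ne o(X).
\end{equation}

Now $K_{\mf m}/U$ has finite index in the group of fractional ideals coprime to $\mf m$. Let $g$ run over the finitely many extensions of $\chi\bar\omega$ to a character of that group. The sum in \eqref{E:ideals} is the average over $g$ of
\[
\bar g(\mf a)\sum_{\NN\mf b\le X,\ (\mf b,\mf m)=1}g(\mf b).
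\]
So Theorem \ref{T:Halasz} applies to some $g$. Absorbing $\NN^{i\tau}$ into $\omega$, we may assume $\tau=0$.

Put $\chi_\p=g(\p)^{\ord_\p}$ for $\p\nmid\mf m$, and $\prod_{v\mid\infty}\chi_v=\omega$. The quotient of $\chi$ by the product of these local characters is trivial on $K_{\mf m}$. By weak approximation,
\[
K^\times/K_{\mf m}\cong\prod_{\p\mid\mf m}K_\p^\times/(1+\mf m\OO_\p).
\]
So this quotient is a product of continuous characters at the primes dividing $\mf m$. Hence $\chi$ is pretentious.
\end{proof}

\subsection{The concentration estimate}
Let $P\in\OO[m,n]$ be a nonzero linear form or an irreducible quadratic form, and let $F$ be its splitting field over $K$. Write $P(z)=c\,N_{F/K}(\zeta(z))$, where $c\in K^\times$ and $\zeta$ is a linear form over $\OO_F$. The image $\zeta(\OO^2)$ has finite index in $\OO_F$.

Let $(\theta_\p)$ be bounded real numbers with $\sum\theta_\p^2/\NN\p<\infty$. For a prime $\fP$ of $F$ above $\p$, let $\vartheta_\fP$ be $\theta_\p$ times the residue degree of $\fP$ over $\p$. Then $\sum\vartheta_\fP^2/\NN\fP<\infty$. Put
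\[
\alpha(X)=\sum_{\NN\p\le X}\ \sum_{\fP\mid\p}\frac{\vartheta_\fP}{\NN\fP}.
\]

\begin{proposition}\label{P:conc}
There is a function $\e(w)\to0$, depending only on $P$ and $(\theta_\p)$, with the following property. Let $\cA$ be a progression in $\OO^2$ whose region is convex and open and whose modulus involves only primes of $S_w$. Then
\[
\limsup_{N\to\infty}\ \E_{\substack{z\in\cA_N\\P(z)\ne0}}\Big|\exp\Big(i\sum_{\p\notin S_w}\theta_\p\ord_\p P(z)\Big)-e^{i(\alpha(N)-\alpha(w))}\Big|\le\e(w).
\]
\end{proposition}

\begin{proof}
We may assume that $S_w$ contains the primes occurring in $c$ or dividing the index of $\zeta(\OO^2)$. Below, $\fP$ runs over the primes of $F$ not above $S_w$. The sum in the exponent is then $\sum_\fP\vartheta_\fP\ord_\fP\zeta(z)$.

For a product $\mf A$ of such primes, let $\pi(\mf A)$ be the proportion of $z\in\cA_N$ with $0\neq\zeta(z)\in\mf A$. With constants depending on $\cA$ and $P$,
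\begin{equation}\label{E:twobounds}
\pi(\mf A)=\frac1{\NN\mf A}+O\Big(\frac{\NN\mf A}N\Big),\qquad\pi(\mf A)\ll\frac1{\NN\mf A}.
\end{equation}
The first estimate is a lattice point count in a convex body, since $\zeta$ maps the residue class defining $\cA$ onto $\OO_F/\mf A$. The second follows by packing, since nonzero elements of $\mf A$ have size $\gg(\NN\mf A)^{1/[F:\Q]}$.

By \eqref{E:twobounds} and dominated convergence, the proportion of $z$ with $\fP^2\mid\zeta(z)$ for some $\fP$ is at most $\sum_\fP\NN\fP^{-2}+o(1)$. This sum tends to $0$ with $w$. For the other $z$, the exponent involves only $\sum_{\fP\mid\zeta(z)}\vartheta_\fP$.

Put $Y=N^{1/20}$. Every $\fP$ dividing $\zeta(z)\neq0$ has norm $O(N^{2D})$. So the primes above those $\p$ with $\NN\p>Y$ contribute, in mean absolute value,
\[
\ll\sum_{Y<\NN\fP\ll N^{2D}}\frac{|\vartheta_\fP|}{\NN\fP}\ll\Big(\sum_{\NN\fP>Y}\frac{\vartheta_\fP^2}{\NN\fP}\Big)^{1/2}=o(1).
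\]
Here we used the Cauchy--Schwarz inequality and Mertens' theorem. In the same way $\alpha(N)-\alpha(Y)=o(1)$.

There remain $O(Y)$ primes $\fP$, each of norm at most $Y^2$. Expand the square and use the first estimate in \eqref{E:twobounds}. The mean square distance of their contribution from $\alpha(Y)-\alpha(w)$ is at most
\[
\sum_\fP\frac{\vartheta_\fP^2}{\NN\fP}+O(Y^6/N).
\]
The first term tends to $0$ with $w$, and the second is $o(1)$.
\end{proof}

\section{Proof of the generalized von Neumann theorem}\label{S:vN}

We may assume $r\ge1$. Replace $z$ by $Az$, where $A$ is a matrix over $\OO$ with nonzero determinant and bottom row $L_0$. Clear denominators in the other forms, and redefine their functions accordingly. We may thus assume
\[
L_0(m,n)=n .
\]
Discarding a region of arbitrarily small volume, we may also assume $\cA_N\subset N\Omega$. Here $\Omega$ is a fixed compact Jordan measurable set on which $|n|_v$ is bounded below for every $v\mid\infty$.

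Let $\Phi(z)$ be the summand in Theorem \ref{T:vN}. Implied constants may depend on $K$, $\Omega$ and the forms. Any other dependence is shown by a subscript. The limit $N\to\infty$ is always taken first.

\subsection{A counting bound}
For a $2\times2$ matrix $M$, let $\ell_M=L_0\circ M$ be its bottom row.

\begin{lemma}\label{L:entropy}
Let $E$ be a finite set of matrices over $\OO$ with nonzero determinant and pairwise non-proportional bottom rows. Put $V=\sum_i|\{Q_i\circ M:M\in E\}|$. For every regular family $\cB$ in $\OO^2$,
\[
\sum_{\xi\in\cB_N}\Big|\sum_{M\in E}\Phi(M\xi)\Big|\le2^{r+s+3}\sqrt{|E|\,V}\;|\cB_N|+o(N^{2D}).
\]
\end{lemma}

\begin{proof}
We may assume that $E$ is nonempty and $|\cB_N|\gg N^{2D}$.

Choose a random set of proportionality classes of linear forms, including each class independently with probability $1/2$. Let $E'$ consist of the $M\in E$ such that $\ell_M$ is chosen and none of $L_1\circ M,\dots,L_s\circ M$ is. The probability that $M\in E'$ does not depend on $M$, and is at least $2^{-s-1}$. So it suffices to prove the bound for the sum over each $E'$, with constant $2^{r+2}$. For $M\in E'$, the form $\ell_M$ is proportional to no other form $L_j\circ M'$ with $M'\in E'$ and $0\le j\le s$.

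Put $Y_M(\xi)=\prod_jf_j(L_j(M\xi))$. Then
\[
\Phi(M\xi)=Y_M(\xi)\prod_iu_i(Q_i\circ M),\qquad u_i(G)=g_i(G(\xi)).
\]
Split $Y_M$ and the $u_i$ into real and imaginary parts. This produces $2^{r+1}$ sums. Each is affine in each of the $V$ real variables coming from the $u_i(G)$, and is odd in those with $i=1$. So its absolute value is at most $\max_uZ_u(\xi)$, where $u$ runs over the $2^V$ assignments of signs to these variables and
\[
Z_u(\xi)=\sum_{M\in E'}\varsigma_M(u)\,y_M(\xi).
\]
Here $\varsigma_M(u)=\pm1$, and $y_M$ is the real or imaginary part of $Y_M$.

For $|y|\le1$ we have $e^{ty}\le\cosh t+y\sinh t$. Therefore, for $t>0$,
\[
\E_{\xi\in\cB_N}e^{tZ_u(\xi)}\le\E_{\xi\in\cB_N}\prod_{M\in E'}\big(\cosh t+\varsigma_M(u)\,y_M(\xi)\sinh t\big).
\]
Expand the product, and write each $y_M$ in terms of $Y_M$ and $\overline{Y_M}$. Every nonconstant term is a product of bounded functions of linear forms. It contains a factor $f_0(\ell_M(\xi))$, or its conjugate, whose form is proportional to none of the others. By Lemma \ref{L:linear}, its average tends to $0$. So the right side is at most $e^{t^2|E|/2}+o(1)$. By Jensen's inequality,
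\[
\E_{\xi\in\cB_N}\max_uZ_u(\xi)\le\frac{V\log2}t+\frac{t|E|}2+o(1).
\]
Taking $t=\sqrt{V/|E|}$ gives the bound $2\sqrt{|E|V}+o(1)$.
\end{proof}

We now arrange most of the sum into cells $\{M\xi:M\in E\}$ on which $V$ is much smaller than $|E|$.

\subsection{A preliminary sieve}
Let $\mathcal P$ be as in Lemma \ref{L:moves}, and let $\kappa$ be large. A \emph{$\kappa$-modulus} is a generator $q$ of a squarefree product of primes in $\mathcal P$ with
\[
\kappa\le\sum_{\p\mid q}\frac1{\NN\p}\le\kappa+1 .
\]
For such $q$,
\begin{equation}\label{E:delta}
\delta(q):=\prod_{\p\mid q}\Big(1-\frac1{\NN\p}\Big)\asymp e^{-\kappa}.
\end{equation}

\begin{proposition}\label{P:sieved}
For every $\e>0$ there is $\kappa$ such that, for every $\kappa$-modulus $q$,
\[
\limsup_{N\to\infty}N^{-2D}\Big|\sum_{\substack{z=(m,n)\in\cA_N\\(n,q)=1}}\Phi(z)\Big|\le\e\,\delta(q).
\]
\end{proposition}

This implies Theorem \ref{T:vN}. Indeed, for any $J$ there are pairwise coprime $\kappa$-moduli $q_1,\dots,q_J$. Put $\nu_j(z)=\delta(q_j)^{-1}1_{(n,q_j)=1}$. The functions $\nu_j-1$ are asymptotically orthogonal on $\cA_N$, and have mean square $O(e^\kappa)$. By the Cauchy--Schwarz inequality,
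\[
\limsup_{N\to\infty}N^{-2D}\Big|\sum_{z\in\cA_N}\Phi(z)\Big(1-\frac1J\sum_{j}\nu_j(z)\Big)\Big|\ll\sqrt{e^\kappa/J}.
\]
Letting $J\to\infty$, the proposition bounds $\limsup N^{-2D}|\sum_{\cA_N}\Phi|$ by $\e$.

For the rest of the section, fix a $\kappa$-modulus $q$ and put $H=\|q\|\ge1$. Call $z=(m,n)\in\OO^2\cap N\Omega$ \emph{sifted} if $(n,q)=1$. There are $O(\delta(q)N^{2D})$ sifted points.

Call a sifted point \emph{rich} if, for each $i$, at least $\frac32\kappa$ primes $\p\mid q$ satisfy $\ord_\p Q_i(z)=1$. As $N\to\infty$, the ratio $m/n$ of a sifted point equidistributes modulo $q^2$. By Lemma \ref{L:moves}(1), for each $i$ the events $\ord_\p Q_i(z)=1$ become independent, with probabilities $2(\NN\p^{-1}-\NN\p^{-2})$. Their number has mean $2\kappa+O(1)$ and variance $O(\kappa)$. By Chebyshev's inequality,
\begin{equation}\label{E:poor}
\#\{z\text{ sifted and not rich}\}\ll\kappa^{-1}\delta(q)N^{2D}.
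\end{equation}

\subsection{Frames}
Let $z=(m,n)$ be sifted. Put $x=m/n\in K_\infty$, and choose $b\in\OO$ with $m\equiv bn\bmod q$. Define
\[
h_b=\begin{pmatrix}q&b\\0&1\end{pmatrix},\qquad a_x=\begin{pmatrix}q/H&xH\\0&H\end{pmatrix}.
\]
Both matrices have determinant $q$, and
\[
h_b\OO^2=\OO z+q\OO^2,\qquad a_x^{-1}z=(0,n/H).
\]
Fix a small $\eta\in(0,1)$, and let $B$ be given by Theorem \ref{T:Mahler}. A \emph{frame} for $z$ is a matrix $M\in h_b\,SL_2(\OO)$ with $\|a_x^{-1}M\|\le B$.

\begin{lemma}\label{L:frames}
All but $O(\eta^{2D}\delta(q)N^{2D})$ sifted points have a frame.
\end{lemma}

\begin{proof}
Put $y=(x-b)/q$, a well defined point of $K_\infty/\OO$. The matrix $a_x^{-1}h_b$ has determinant $1$, and it sends $(d,c)\in\OO^2$ to $(H(d-cy),\,c/H)$. Suppose $z$ has no frame. By Theorem \ref{T:Mahler}, there is $(d,c)\neq0$ with
\[
\|c\|\le\eta H,\qquad\|d-cy\|\le\eta/H .
\]
We have $c\neq0$, since otherwise $\|d\|<1$.

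There are $O((\eta H)^D)$ choices of $c\ne0$, and multiplication by each preserves Haar measure on $K_\infty/\OO$. So $y$ lies in a Jordan measurable set of measure $O(\eta^{2D})$.

As $N\to\infty$, the variables $x$ and $b$ become independent. The first has a bounded density on a bounded set, and the second is uniform modulo $q$. So the limiting distribution of $y$ has a density bounded independently of $q$. The lemma follows.
\end{proof}

Write a frame as $M=a_x\omega$, where $\det\omega=1$ and $\|\omega\|\le B$. With $\xi=M^{-1}z$, we get
\begin{equation}\label{E:frame}
\xi\in\OO^2,\qquad\|\xi\|\ll_BN/H,\qquad\|M\|\ll_BH,\qquad|\ell_M|_v\gg_BH\quad(v\mid\infty).
\end{equation}
Moreover, the entries of $\ell_M$ generate the unit ideal, as do those of the bottom row of $h_b$. In particular only finitely many matrices occur as frames.

\begin{lemma}\label{L:labels}
The frames can be split into $O_B(1)$ classes, within each of which the bottom rows are pairwise non-proportional.
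\end{lemma}

\begin{proof}
Suppose that frames $M,M'$ have proportional bottom rows. Both rows generate the unit ideal, and both determinants are $q$. So
\[
M'=\begin{pmatrix}\varepsilon^{-1}&d\\0&\varepsilon\end{pmatrix}M
\]
for a unit $\varepsilon$ and some $d\in\OO$. By \eqref{E:frame}, $\|\varepsilon\|$, $\|\varepsilon^{-1}\|$ and $\|d\|$ are $O_B(1)$. So each $M$ is related in this way to $O_B(1)$ frames $M'$.
\end{proof}

Order the frames. Let $\mathcal G$ be the set of rich points of $\cA_N$ that have a frame. For $z\in\mathcal G$, let $M(z)$ be its first frame. For $\xi\in\OO^2$, define
\[
E(\xi)=\{M:\ M\xi\in\mathcal G,\ M(M\xi)=M\},\qquad V(\xi)=\sum_{i=1}^r|\{Q_i\circ M:M\in E(\xi)\}| .
\]
The cells $\{M\xi:M\in E(\xi)\}$ partition $\mathcal G$. Hence
\begin{equation}\label{E:edges}
\sum_\xi|E(\xi)|\ll\delta(q)N^{2D}.
\end{equation}
Being a frame for $z$ is a congruence condition together with a semialgebraic condition on $z/N$. So for each nonempty set $E$ of frames, the sets $\{\xi:E(\xi)=E\}$ form a regular family.

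\subsection{The quadratic forms take few values}
\begin{lemma}\label{L:few}
We have $\sum_\xi V(\xi)\ll_B2^{-3\kappa/2}N^{2D}$.
\end{lemma}

\begin{proof}
Fix $i$. For $B'\ge1$, call a pair $(M',\xi)$ \emph{tame} if:
\begin{itemize}
\item $M'$ is a matrix over $\OO$ with $\det M'=q$ and $\|M'\|\le B'H$;
\item $\xi\in\OO^2$ and $\|\xi\|\le B'N/H$;
\item $z'=M'\xi$ is nonzero modulo every $\p\mid q$, and $|z'|_v\ge N/B'$ for every $v\mid\infty$.
\end{itemize}

Let $M\in E(\xi)$, and apply Lemma \ref{L:moves}(2) to the rich point $z=M\xi$. Since $M\OO^2=\OO z+q\OO^2$, we obtain at least $2^{3\kappa/2}$ matrices $M'=\tau M$ over $\OO$ with $Q_i\circ M'=Q_i\circ M$. By \eqref{E:frame} and the bound on $\tau$, all the pairs $(M',\xi)$ are tame for some $B'\ll_B1$. Different pairs $(Q_i\circ M,\xi)$ give disjoint sets of tame pairs. So it suffices to show that there are $O_{B'}(N^{2D})$ tame pairs.

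There are $O_{B'}(N^{2D})$ possible points $z'$. Suppose that tame pairs $(M',\xi')$ and $(M'',\xi'')$ give the same $z'$. The lattices $M'\OO^2$ and $M''\OO^2$ both contain $\OO z'+q\OO^2$, and all three have index $\NN q$. So they coincide, and $\gamma=M'^{-1}M''$ lies in $SL_2(\OO)$.

The entries of $\gamma$ are $\pm\det(c',c'')/q$, where $c'$ is a column of $M'$ and $c''$ is a column of $M''$. We have the identity
\[
\det(c',c'')\,z'=\det(z',c'')\,c'-\det(z',c')\,c'' .
\]
Each determinant on the right is $\pm q$ times a coordinate of $\xi'$ or $\xi''$. So at every infinite place the right side has size at most $2B'^2|q|_vN$. Since $|z'|_v\ge N/B'$, it follows that $\|\gamma\|\le2B'^3$. Thus each $z'$ comes from $O_{B'}(1)$ tame pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sieved}]
For each nonempty set $E$ of frames, split $E$ as in Lemma \ref{L:labels}. Apply Lemma \ref{L:entropy} to each part, with the regular family $\{\xi:E(\xi)=E\}$. Summing over the finitely many $E$ gives
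\[
\Big|\sum_{z\in\mathcal G}\Phi(z)\Big|\ll_B\sum_\xi\sqrt{|E(\xi)|\,V(\xi)}+o(N^{2D}).
\]
By the Cauchy--Schwarz inequality, \eqref{E:edges}, Lemma \ref{L:few} and \eqref{E:delta}, the last sum is
\[
\ll_B\big(\delta(q)\,2^{-3\kappa/2}\big)^{1/2}N^{2D}\ll\delta(q)\,\big(e/2^{3/2}\big)^{\kappa/2}N^{2D}.
\]
Now add the points excluded in \eqref{E:poor} and Lemma \ref{L:frames}. The limit superior in the proposition is then
\[
\ll\delta(q)\Big(\eta^{2D}+\kappa^{-1}+O_B(1)\big(e/2^{3/2}\big)^{\kappa/2}\Big).
\]
Choose $\eta$ small, which fixes $B$. Since $e<2^{3/2}$, we can then take $\kappa$ large.
\end{proof}

\section{Proofs of the recurrence results}\label{S:recurrence}

\begin{proof}[Proof of Proposition \ref{P:limit}]
Since $R$ is admissible, we can write
\[
R_i(m/n)=c_i\prod_PP(m,n)^{e_{P,i}},\qquad c_i\in K^\times .
\]
Here $P$ runs over finitely many pairwise non-proportional forms over $\OO$, each linear or irreducible quadratic. The vectors $e_P$ of the linear forms generate $\Z^\ell$. For $\bchi\in\MM^\ell$,
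\begin{equation}\label{E:factor}
\bchi(R(m/n))=\prod_i\chi_i(c_i)\prod_P\bchi^{e_P}(P(m,n)).
\end{equation}

\emph{Case 1: some $\chi_i$ is not pretentious.} The pretentious functions form a group, and $\chi_i$ lies in the group generated by the $\bchi^{e_P}$ with $P$ linear. So one of these is not pretentious. It is aperiodic by Theorem \ref{T:dich}, and uniform by Theorem \ref{T:Sun}. Apply Theorem \ref{T:vN} to \eqref{E:factor}, with this $P$ as $L_0$. For all $w$ and $j$ we get
\[
\lim_{N\to\infty}\E_{w,j,N}\bchi(R(\cdot))=0 .
\]
We put $b_X(\bchi)=0$.

\emph{Case 2: every $\chi_i$ is pretentious.} Choose local components $\chi_{i,v}$ with angles $\theta_{i,\p}$, setting $\theta_{i,\p}=0$ at the finitely many exceptional primes. Put $\theta_{P,\p}=\sum_ie_{P,i}\theta_{i,\p}$. Let $\alpha_P$ be the function attached to $P$ and these angles in Section \ref{S:class}. Define
\[
b_X(\bchi)=\prod_v1_{\{\bchi_v^{e_v}=1\}}\cdot\exp\Big(i\sum_P\alpha_P(X)\Big).
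\]

For large $w$, the $c_i$ are units and the $\chi_{i,\p}$ are unramified outside $S_w$. So for $z=(m,n)\in\cA_N^{\mathbf t}$,
\[
\bchi(R(m/n))=\prod_{v\in S_w}\bchi_v(R(m/n))\cdot\prod_P\exp\Big(i\sum_{\p\notin S_w}\theta_{P,\p}\ord_\p P(z)\Big).
\]
By Proposition \ref{P:conc}, the second product is close in mean to
\[
\exp\Big(i\sum_P\big(\alpha_P(N)-\alpha_P(w)\big)\Big).
\]
After letting $N\to\infty$, the error tends to $0$ with $w$, uniformly in $j$ and $\mathbf t$.

For fixed $w$, the first product differs from $\prod_{v\in S_w}\bchi_v(R(t_v))$ by a quantity that tends to $0$ as $j\to\infty$. By \eqref{E:local}, its average over $\mathbf t$ tends to $\prod_{v\in S_w}1_{\{\bchi_v^{e_v}=1\}}$. For large $w$ this equals the product over all places. This proves the limit formula.

It remains to make the choices in Case 2 measurable. Fix $k\in\N$, and consider the families $(\chi_v)$ such that:
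\begin{itemize}
\item each $\chi_\p$ is trivial on the units congruent to $1$ modulo $k!$;
\item the archimedean components lie in the $k$-th set of a fixed exhaustion of the dual of $K_\infty^\times$ by compact sets;
\item $\sum_{\p\nmid k!}\theta_\p^2/\NN\p\le k$.
\end{itemize}
These families form a compact metrizable space, which maps continuously to $\MM$. The images, as $k$ varies, exhaust the pretentious functions. A continuous surjection between compact metric spaces has a Borel section. So the local components can be chosen as Borel functions of $\chi$. For the trivial character we choose trivial components, and then $b_X=1$.
\end{proof}

This completes the proof of Theorem \ref{T:main}.

\subsection{Further discussions}\label{SS:further}
\subsubsection{Curves with too few rational boundary points}
The randomness in Lemma \ref{L:entropy} comes from a linear form. So Theorem \ref{T:vN} says nothing about products of irreducible quadratic forms alone. This is why admissibility requires the rational boundary points to generate $\Z^\ell$. In particular, the conic $x^2+y^2=2z^2$ over $\Q$ is not covered.

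\subsubsection{Boundary points of higher degree}
Lemma \ref{L:few} rests on the infinite automorphism group of a binary quadratic form. An irreducible binary form of higher degree has only finitely many automorphisms, and our count gives no saving for it.

\subsubsection{Three variables}
Theorem \ref{T:main} is a single recurrence theorem: each ratio $x_i/y_i$ has its own denominator. A monochromatic solution of $ax^2+by^2+cz^2=0$ requires two ratios with a common denominator, which is a double recurrence problem. A counting argument of our type would need a lower bound for the entropy of functions of a product $L_1L_2$ of linear forms. We do not have such a bound.

\appendix
\section{Seminorm estimates}

The following is the usual generalized von Neumann inequality (compare \cite{GT}), in the form needed above.

\begin{lemma}\label{L:linear}
Let $\ell_0,\dots,\ell_k\in\OO[m,n]$ be nonzero linear forms, with $\ell_0$ proportional to none of the others. Let $h_j\colon\OO\to\U$, possibly depending on $N$, with $h_0$ uniform. Then for every regular family $\cB$ in $\OO^2$,
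\[
\sum_{\xi\in\cB_N}\prod_{j=0}^kh_j(\ell_j(\xi))=o(N^{2D}).
\]
\end{lemma}

\begin{proof}
Two of the forms $\xi_1,\xi_2,\xi_1+\xi_2$, say $\ell'$ and $\ell''$, are not proportional to $\ell_0$. They are coordinates on $\OO^2$. Up to an error of arbitrarily small density, the indicator of $\cB_N$ is a finite sum of products $h'(\ell'(\xi))\,h''(\ell''(\xi))$, where $h',h''$ are indicators of progressions. Add these two factors to the list.

We may now sum over all $\xi\in\OO^2$, and we may truncate every $h_j$ to $[CN]$ for some constant $C$. Choose a rational prime $p\in[C'N,2C'N]$, with $C'$ large. Then neither this sum nor the Gowers sums of $h_0$ change when we pass to $\OO/p\OO$.

For $j\ge1$, choose a nonzero $w_j\in\OO^2$ with $\ell_j(w_j)=0$. Then $\ell_0(w_j)\ne0$, so it is invertible modulo $p$ for large $N$. Replace $\xi$ by $\xi+\sum_jt_jw_j$ and average over $t_j\in\OO/p\OO$. The factor $h_j$ does not depend on $t_j$. So $k$ applications of the Cauchy--Schwarz inequality bound the average over $(\OO/p\OO)^2$ by $\|h_0\|_{U^k(\OO/p\OO)}$. This tends to $0$.
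\end{proof}

\end{document}
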